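\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\on}{\operatorname}
\newcommand{\Ind}{\on{Ind}}\newcommand{\Res}{\on{Res}}\newcommand{\Rep}{\on{Rep}}
\newcommand{\Ext}{\on{Ext}}\newcommand{\Hom}{\on{Hom}}\newcommand{\sgn}{\on{sgn}}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cI}{\mathcal I}\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}\newcommand{\cM}{\mathcal M}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}\newcommand{\cY}{\mathcal Y}\newcommand{\cZ}{\mathcal Z}
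\newcommand{\sD}{\mathsf D}\newcommand{\sH}{\mathsf H}\newcommand{\sT}{\mathsf T}
\newcommand{\sV}{\mathsf V}\newcommand{\one}{\mathbf 1}\newcommand{\hL}{\widehat{\mathcal L}}

\begin{document}

\title{The Cohomology of Multiplicative Quiver Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the rational cohomology groups, with their weight filtration, of the multiplicative quiver variety $\cM^q_\theta(\alpha)$ of Crawley-Boevey--Shaw, for every quiver, every dimension vector, and all generic parameters. The answer is the finite-length part of a local cohomology group on a product of Hilbert schemes of points in the plane, one for each vertex. The coefficients are a tensor product of explicit complexes, one for each arrow. The cohomology thereby acquires a third grading, whose Euler characteristic is given by a closed formula in Macdonald polynomials.
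\end{abstract}

\maketitle

\section{Introduction}
Let $Q=(I,\Omega)$ be a finite quiver, possibly with loops and multiple arrows, and let $\alpha\neq0$ be a dimension vector. A point of $\Rep(\alpha)$ assigns to each arrow $h\colon s(h)\to t(h)$ a linear map $a_h\colon\mathbb C^{\alpha_{s(h)}}\to\mathbb C^{\alpha_{t(h)}}$ and a map $b_h$ in the opposite direction, with $1+a_hb_h$ invertible. Put $G=\prod_iGL(\alpha_i)$. The moment map $\mu\colon\Rep(\alpha)\to G$ multiplies, at the vertex $i$ and in a fixed order, the factors $1+a_hb_h$ with $t(h)=i$ and $(1+b_ha_h)^{-1}$ with $s(h)=i$. For $q\in(\mathbb C^\times)^I$ and $\theta\in\mathbb Z^I$, the \emph{multiplicative quiver variety} \cite{CBS,Ya} is
\[
\cM^q_\theta(\alpha)=\mu^{-1}(q)/\!\!/_\theta\, G .
\]
We call $(q,\theta)$ \emph{generic} if $\beta=\alpha$ is the one and only solution of $q^\beta=1$, $\theta\cdot\beta=0$ with $0\ne\beta\le\alpha$. The variety is then empty or smooth of dimension $2d$, where $d=1+\sum_h\alpha_{s(h)}\alpha_{t(h)}-\sum_i\alpha_i^2$.

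McGerty and Nevins \cite{MN} proved that tautological classes generate the pure part of the cohomology of $\cM^q_\theta(\alpha)$. The whole cohomology has been computed in two main cases. Star-shaped quivers give genus zero character varieties. Their Betti numbers were found by Mellit \cite{Me} using non-abelian Hodge theory, and their mixed Hodge polynomials are the subject of a conjecture of Hausel, Letellier and Rodriguez-Villegas \cite{HLRV}. (For closed surfaces, the pure part of the analogous conjecture was recently proved in \cite{SV}.) The case $\alpha=(1,\dots,1)$ was treated by Dancso, McBreen and Shende \cite{DMS}. For general $Q$ and $\alpha$ we know of no earlier description of the Betti numbers, even a conjectural one.

\subsection{Results}
Let $X_n$ be the Hilbert scheme of $n$ points in the plane. It carries the universal ideal $\cI_n\subset\cO_{X_n}[x,y]$, the tautological bundle $\cV=\cO_{X_n}[x,y]/\cI_n$, the line bundle $\cO(1)=\det\cV$, and the Procesi bundle $\cP_n$. The algebra
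\[
A_n=R_n\rtimes\mathfrak S_n,\qquad R_n=\mathbb C[x_1,y_1,\dots,x_n,y_n],
\]
acts on $\cP_n$, and $A_m$ acts on the $m$th tensor power $\cI_n^{\otimes m}$ of $\cI_n$ over $\cO_{X_n}$. Define a perfect complex on $X_n\times X_m$ by
\begin{equation}\label{eq:S}
\cS_{n,m}=\cP_m^\vee\otimes^{L}_{A_m}\cI_n^{\otimes m}.
\end{equation}
This imitates Arinkin's formula for the Poincar\'e sheaf \cite{Ar}. For $m=1$ it is the ideal sheaf of the universal subscheme. On $X_\alpha=\prod_iX_{\alpha_i}$ we put
\[
\cE_\alpha=\bigotimes_{h\in\Omega}\on{pr}_{t(h),s(h)}^*\,\cS_{\alpha_{t(h)},\alpha_{s(h)}},\qquad \cO(1)=\cO(1)\boxtimes\dots\boxtimes\cO(1),
\]
with derived tensor products and pullbacks.

A point of $X_\alpha$ determines $N=\sum\alpha_i$ points of the plane. Let $X^\circ_\alpha$ be the locus where their sum is zero, and let $Z^\circ_x\subset X^\circ_\alpha$ be the locus where they all lie on the line $x=0$. Let
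\[
\sV^l(\alpha)\subseteq H^{N-1+l}_{Z^\circ_x}\big(X^\circ_\alpha,\ \cE_\alpha(-1)\big),\qquad l\in\mathbb Z,
\]
be the sum of all finite-dimensional submodules over the ring $H^0(X^\circ_\alpha,\cO)$. Everything here is equivariant for the torus scaling $x$ and $y$. So $\sV^l(\alpha)$ is the sum of pieces $\sV^l_{r,s}(\alpha)$, where $x^ry^s$ has bidegree $(r,s)$. Our main result is:

\begin{thm}\label{main}
Let $Q$ and $\alpha$ be arbitrary and let $(q,\theta)$ be generic. Then the cohomology of $\cM^q_\theta(\alpha)$ has only even weights, and
\[
\on{Gr}^W_{2d+2w}H_c^{2d+i}\big(\cM^q_\theta(\alpha),\mathbb C\big)\ \cong\bigoplus_{r-s=w,\ \ 2r+l=i}\sV^l_{r,s}(\alpha)\qquad\text{for all }i,w\in\mathbb Z .
\]
\end{thm}

By Poincar\'e duality this determines the ordinary cohomology as well. The isomorphism is one of vector spaces; we make no claim about the cup product.

The right-hand side has one grading more than the left. Put
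\[
\mathbb H_\alpha(u,v)=\sum_{l,r,s}(-1)^l\dim\sV^l_{r,s}(\alpha)\,u^rv^s .
\]
For a partition $\lambda$ let $\widetilde H_\lambda$ be the modified Macdonald polynomial and let $B_\lambda=\sum u^rv^s$, summed over $s\ge0$ and $0\le r<\lambda_{s+1}$. In plethystic notation, set
\[
\mathsf S_{\lambda\kappa}=\widetilde H_\kappa\big[1-(1-u)(1-v)B_\lambda;\,u^{-1},v^{-1}\big],
\]
\[
\mathsf w_\lambda=\prod_{\square\in\lambda}\big(u^{\on{arm}(\square)+1}-v^{\on{leg}(\square)}\big)\big(u^{\on{arm}(\square)}-v^{\on{leg}(\square)+1}\big).
\]

\begin{thm}\label{formula}
For every quiver $Q$,
\[
\sum_{(\lambda^i)_{i\in I}}\ \prod_{i\in I}\frac{z_i^{|\lambda^i|}}{\mathsf w_{\lambda^i}}\ \prod_{h\in\Omega}\mathsf S_{\lambda^{t(h)}\lambda^{s(h)}}
=\on{Exp}\Bigg(\frac{\sum_{\alpha\neq0}\mathbb H_\alpha(u,v)\,z^\alpha}{(u-1)(1-v)}\Bigg),
\]
where the sum on the left is over all $I$-tuples of partitions and $\on{Exp}$ is the plethystic exponential.
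\end{thm}

This series has the shape of the one in \cite{HLRV}, but it is attached to an arbitrary quiver. The factor $\mathsf S_{\lambda\kappa}$ is a form of the Hopf link amplitude of refined Chern--Simons theory \cite{AS}.

The grading by $l$ is nontrivial already for two vertices joined by two arrows and $\alpha=(1,1)$. There $X^\circ_\alpha=\mathbb A^2$ and $\cE_\alpha=\mathfrak m\otimes\mathfrak m$, where $\mathfrak m$ is the ideal of the origin. One finds $\sV^0=\cO/\mathfrak m^2$ and $\sV^{-1}=\Lambda^2(\mathfrak m/\mathfrak m^2)$. Thus $\mathbb H_\alpha=1+u+v-uv$, and the Betti numbers of the surface $\cM^q_\theta(\alpha)$ are $1,1,2$.

\subsection{Method of Proof}
We study the direct image of the constant sheaf under $\mu$, which is a convolution of complexes attached to the arrows. Non-abelian Hodge theory is not used.

The first step (Section \ref{sec:flags}) shows that its generic stalks can be read off from its projection to the category of unipotent character sheaves. We add flags, use a Harder--Narasimhan stratification that is perfect in the sense of Atiyah--Bott \cite{AB}, and remove the flags by Springer theory, much as in \cite{Me2}.

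Unipotent character sheaves on $GL_n$ were related to sheaves on $X_n$ by Ho and Li \cite{HL2}, building on \cite{Li} and motivated by conjectures of Gorsky, Negu\c t and Rasmussen \cite{GNR}. We need to know in addition that convolution becomes the tensor product, compatibly with induction from the torus. This is the second step (Section \ref{sec:conv}). The difficulty is the formality of a certain kernel. Equivariant localization confines the obstruction to the most singular stratum. Associativity and commutativity of convolution then force it to vanish, by an argument modelled on Drinfeld's treatment of twists \cite{Dr}.

The third step (Section \ref{sec:arrow}) identifies the complex of a single arrow with the dual of $\cS_{n,m}$. The steps are combined in Section \ref{sec:proofs}.

\subsection{Notation}
From now on the coefficient field is $k=\overline{\mathbb Q}_\ell\cong\mathbb C$, and Hilbert schemes are taken over $k$. Groups and representation spaces are taken over $\overline{\mathbb F}_p$ with $p\gg0$. This is harmless: spreading out over a finitely generated ring and specializing preserves genericity and the weight-graded dimensions of $H_c^*$.

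We use the graded sheaves of \cite{HL1}. They form stable $\infty$-categories with the six operations and a conservative functor to $\ell$-adic sheaves. Every mixed sheaf defines a graded sheaf, and the Hom complexes are the geometric ones, graded by weight. All functors are derived, all subcategories are closed under weight twists, and $\langle d\rangle=[2d](d)$. A star denotes the graded dual.

For a product $G$ of general linear groups, $T\subset B=TU$ and $W$ have their usual meaning and $\nu=\dim G/B$. We write $X,\cP,R,A$ for the corresponding products of the $X_n,\cP_n,R_n,A_n$, and $k[x],k[y]\subset R$ for the subrings generated by the $x_j$ and by the $y_j$. The averages of the $x_j$ and $y_j$ are $\bar x$ and $\bar y$. Thus $R=R^\circ\otimes R_1$, where $R^\circ$ is generated by differences and $R_1=k[\bar x,\bar y]$. Likewise $A=A^\circ\otimes R_1$ and $X=X^\circ\times\mathbb A^2$.

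\section{Hilbert Schemes and Formality}
\subsection{The Procesi Bundle}
Let $X=X_n$, and let $I_\lambda\in X$ be the monomial ideal whose quotient has character $B_\lambda$. We use the following results of Haiman and Bridgeland--King--Reid \cite{H1,H2,BKR}.
\begin{enumerate}
\item[(P1)] The bundle $\cP$ is a quotient algebra of $\cO\otimes R$. It satisfies $\cP^{\mathfrak S_n}=\cO$, $\cP^{\mathfrak S_{n-1}}=\cV$ and $\cP^\vee\cong\cP(-1)\otimes\sgn$. Its fiber at $I_\lambda$ has Frobenius series $\widetilde H_\lambda$.
\item[(P2)] The functor $R\Gamma(X,\cP\otimes-)$ is an equivalence onto the derived category of $A$-modules, with inverse $\cP^\vee\otimes_A-$. It sends $\cO$ to $R$.
\end{enumerate}
By Grothendieck duality, for perfect $\cG$ the complex $R\Gamma(\cP^\vee\otimes\cG^\vee)$ is the $R$-dual of $R\Gamma(\cP\otimes\cG)$.

Let $Z\subset X$ be the locus where $y$ acts nilpotently on $\cV$. It is the union of the strata $Z_\lambda\ni I_\lambda$ on which $\dim y^{j-1}\cV/y^j\cV=\lambda_j$ for all $j$. Each $Z_\lambda$ is an affine space of dimension $n$ \cite{ES}. Its closure meets $Z_\kappa$ only if $\kappa\trianglerighteq\lambda$ in the dominance order. It lies in the affine open set $U_\lambda$ on which the monomials outside $I_\lambda$ form a basis of $\cV$.

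\begin{lemma}\label{lem:cells}
\mbox{}
\begin{enumerate}
\item If $\cG$ is a vector bundle, then $H^i_Z(X,\cG)=0$ for $i\ne n$.
\item Let $S^\lambda$ be the Specht module and regard $k[x]$ as $R/(y_1,\dots,y_n)$. Then $\cG_\lambda=\cP^\vee\otimes_A(k[x]\otimes S^\lambda)$ is a sheaf whose support contains $Z_\lambda$ and lies in $\bigcup_{\kappa\trianglerighteq\lambda}Z_\kappa$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) holds because the strata are smooth, affine and of codimension $n$. For (2), the $y_j$ form a regular sequence on $\cP$, since $\dim Z=n$. Hence $\cG_\lambda=(\cP/(y)\cP\otimes S^{\lambda'})^W(-1)$ is Cohen--Macaulay of dimension $n$, and its support is a union of closures $\overline Z_\kappa$. The fiber of $\cP/(y)\cP$ at $I_\kappa$ has Frobenius series $\widetilde H_\kappa|_{v=0}$, so it is the permutation module of type $\kappa'$. Therefore $I_\kappa$ lies in the support if and only if $\kappa\trianglerighteq\lambda$. Only such $\overline Z_\kappa$ can occur, and among them only $\overline Z_\lambda$ contains $I_\lambda$.
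\end{proof}

Call an element of a $k[x]^W$-module \emph{$x$-torsion} if it is supported on the locus $x_1=\dots=x_n$.

\begin{lemma}\label{lem:HH}
For odd $e$, the groups $\Ext^e_{R^\circ\otimes R^\circ}(A^\circ,A^\circ)$ and $\Ext^e_{X^\circ\times X^\circ}(\cO_\Delta,\cO_\Delta)$ have no nonzero $x$-torsion.
\end{lemma}
\begin{proof}
The bimodule $A^\circ$ is the sum of the structure sheaves of the graphs of the elements of $W$. The Ext groups between the graphs of $w$ and $w'$ are free modules over the coordinate ring of the fixed space of $w^{-1}w'$. If this space is nonzero, it has points with $x\neq0$, so there is no $x$-torsion. If it is zero, the graphs are transverse and only $\Ext^{2n-2}$ is nonzero. By (P2), the second group consists of the $W\times W$-invariants in the first.
\end{proof}

\subsection{Totalization}
Give an element of bidegree $(r,s)$ the cohomological degree $2r$ and the weight $2r-2s$. A bigraded algebra $C$ is then a weight-graded dg algebra with zero differential. Let $\sD(C)$ be the derived category of its weight-graded dg modules. Every complex of bigraded $C$-modules defines an object of $\sD(C)$ by totalization, and we denote it by the same symbol. Gluing over torus-stable affine open sets defines $\sD(X)$, and (P2) gives $\sD(X)\simeq\sD(A)$.

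Let $\sD_y$ denote the subcategory of objects on whose cohomology the $y_j$ act locally nilpotently. On $X$ these are the objects supported on $Z$. Let $\Gamma$ be the corresponding local cohomology functor. A finitely generated bigraded module is $y$-adically complete in the graded sense, so $\Gamma$ does not change Ext groups between perfect complexes. This remains true after inverting a homogeneous element of $k[x]$. Colimit-preserving multilinear functors between the categories $\sD_y$ correspond to multimodules in $\sD_y$, which we call their \emph{kernels}.

\subsection{Obstructions to Formality}\label{sec:obs}
We recall some standard facts. Let $C$ have finite global dimension, and let $M\in\sD(C)$ have as cohomology, up to shift, a bigraded module $H$. Homological perturbation gives a model
\[
M\cong(P,\ \partial+\partial_3+\partial_5+\cdots),
\]
where $(P,\partial)$ is a finite projective resolution of $H$ and $\partial_e$ lowers the resolution index by $e$. Only odd $e$ occur, because $C$ lives in even degrees. Call $M$ \emph{$e$-formal} if we can arrange that $\partial_j=0$ for $3\le j<e$. Then $\partial_e$ defines a class
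\[
o_e(M)\in\Ext^e_C(H,H).
\]
An isomorphism in $\sD(C)$ lifts to a filtered map of models, and comparing terms of order $e$ shows that it preserves $o_e$. If $o_e(M)=0$, a change of basis removes $\partial_e$. So $M$ is \emph{formal}, that is, isomorphic to its cohomology, exactly when all the successive classes $o_e(M)$ vanish.

One may compute $o_e$ from any model in which $(P,\partial)$ is a bounded complex with a single cohomology module, by lifting to a projective model order by order. Consequently $o_e$ is compatible with restriction of scalars and with central localization. Moreover,
\begin{equation}\label{eq:add}
o_e(M\otimes M')=o_e(M)\otimes1+1\otimes o_e(M')
\end{equation}
for a tensor product of $e$-formal multimodules, provided $\on{Tor}(H,H')$ lives in a single degree. If a restriction of scalars is injective on $\Ext^*(H,H)$, then $e$-formality can be tested after restriction. This applies in particular to $R\subset A$.

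\section{Flagged Representations and their Moduli}\label{sec:flags}
\subsection{Flags and Local Systems}
Let $J$ index the coordinates of $T\subset G=\prod GL(\alpha_i)$, so that $|J|=N$. The stack $\cY_J=\mu^{-1}(B)/B$ classifies representations together with a $\mu$-stable complete flag at each vertex, the steps being labelled by $J$. The eigenvalues of $\mu$ on the graded lines give a map
\[
\cY_J\longrightarrow T^1=\{t\in T\mid \textstyle\prod_jt_j=1\}.
\]
The Chern classes $x_j$ of these lines act on cohomology. Each subset $C\subseteq J$ has a dimension vector, hence a stack $\cY_C$. Put $c(J)=\frac12\dim\Rep(\alpha)-\nu$, and define $c(C)$ likewise.

Let $\cL_r$ be the unipotent local system on $T$ with fiber $k[y]/(y)^r$, where the $y_j$ are the logarithms of monodromy. Cohomology with coefficients in $\hL$ means the inverse limit over $r$, taken in each degree and weight. A tame character $\chi=(\chi_j)_{j\in J}$ gives a Kummer sheaf $\cL_\chi$ on $T$.

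For the maps $T/T\xleftarrow{\mathsf p}B/B\xrightarrow{\mathsf q}G/G$ put $\Ind=\mathsf q_*\mathsf p^*$. The Grothendieck--Springer space is a small resolution of $G\times_{T/W}T$. This gives the \emph{Springer isomorphisms} $\Ind(w_*\cL)\cong\Ind\cL$, natural in complexes $\cL$ pulled back from $T$. The constant sheaf is the invariant summand of $\Ind k$. For central $q$, the sign summand of $\Ind\delta_q$ is $\delta_q\langle-\nu\rangle$, where $\delta_q$ is the skyscraper sheaf. By base change,
\begin{equation}\label{eq:bc}
H_c^*(\cY_J,\cL)=H_c^*\big(\Rep(\alpha)/G,\ \mu^*\Ind\cL\big).
\end{equation}
In particular $W$ acts on the $R$-module
\[
\sH_J=H_c^*(\cY_J,\hL)\langle c(J)\rangle .
\]
Let $\sT_J\subseteq\sH_J$ consist of the elements killed by a power of every $y_j-y_{j'}$.

Fix an arrow, with maps $a\colon V'\to V$ and $b\colon V\to V'$. We will use the two substitutions
\begin{equation}\label{eq:subst}
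b\mapsto b+\epsilon+ba\epsilon,\qquad\qquad a\mapsto a+\epsilon'+ab\epsilon'.
\end{equation}
The first multiplies $1+ab$ and $1+ba$ on the right by $1+a\epsilon$ and $1+\epsilon a$ respectively. The second multiplies them on the right by $1+\epsilon'b$ and $1+b\epsilon'$.

\begin{lemma}\label{lem:moment}
If $\xi\in\mathfrak g$ satisfies $\on{tr}(\xi\mu^{-1}d\mu)=0$ at a representation, then $\xi$ is an endomorphism of that representation.
\end{lemma}
\begin{proof}
Conjugate $\xi$ by the partial products of $\mu$. For a given arrow, let $\xi_V$ and $\xi_{V'}$ be the conjugates sitting at the sources of $1+ab$ and $1+ba$. Infinitesimal substitutions \eqref{eq:subst} give $\xi_Va=a\xi_{V'}$ and $b\xi_V=\xi_{V'}b$. So each factor of $\mu$ commutes with the adjacent conjugate of $\xi$, and all the conjugates equal $\xi$.
\end{proof}

\subsection{Semistability and Stability}
Choose rational weights $(\vartheta_j)_{j\in J}$, strictly decreasing along each flag, such that distinct nonempty subsets of $J$ have distinct average weights. A subrepresentation inherits flags whose jumps form a subset of $J$, and its slope is the average weight of that subset. Semistable objects are stable and have only scalar endomorphisms. They form an open substack $\cY^s_J$. It is the product of an algebraic space with $B\Gm$, since any graded line trivializes the gerbe of scalars.

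\begin{prop}\label{prop:HN}
Let $\cL$ be $\hL$ or $\cL_\chi$. Then $H_c^*(\cY_J,\cL)\langle c(J)\rangle$ has a filtration, compatible with the $x_j$ and $y_j$, with one subquotient
\[
E_\pi=\bigotimes_{C\in\pi}H_c^*(\cY^s_C,\cL)\langle c(C)\rangle
\]
for each set partition $\pi$ of $J$. The term $E_{\{J\}}$ is a submodule.
\end{prop}
\begin{proof}
The Harder--Narasimhan strata $\cY_\pi$ are indexed by set partitions, the blocks being ordered by slope. The function $\|\pi\|=\sum_C|C|\on{slope}(C)^2$ strictly increases on the boundary of a stratum. It also strictly increases under refinement of $\pi$.

Consider the map $\cY_\pi\to\prod_C\cY^s_C$. Split the filtration by a cocharacter, with parabolic subgroup $P$ and unipotent radical $U_P$. Let $(\rho_0,F_0)$ be a direct sum of stable objects of the given types. The filtered objects with this associated graded are the pairs $(\rho,F)$ with
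\[
\rho\in\rho_0+\Rep_{>0},\qquad F\in U_PF_0,\qquad \mu(\rho)F=F,
\]
where $\Rep_{>0}$ is the space of collections of maps of positive weight. Taking $F_0$ standard, the linearized equation at $(\rho_0,F_0)$ is a map $\Rep_{>0}\oplus(\mathfrak g/\mathfrak b)_{>0}\to(\mathfrak g/\mathfrak b)_{>0}$. A covector annihilating its image is an element $\xi\in\mathfrak u\cap\mathfrak g_{<0}$ as in Lemma \ref{lem:moment}, hence an endomorphism of $(\rho_0,F_0)$. Endomorphisms preserve the Harder--Narasimhan filtration, so $\xi=0$.

Thus the passage to the associated graded is smooth of relative dimension $\dim\Rep_{>0}$ along the split objects. The cocharacter contracts onto these, so it is smooth everywhere and its fibers are affine spaces. Dividing by $U_P$ leaves relative dimension $\dim\Rep_{>0}-\dim U_P=c(J)-\sum c(C)$. Therefore $H_c^*(\cY_\pi,\cL)\langle c(J)\rangle=E_\pi$.

The operator $x_j-x_{j'}$ is nilpotent on $E_\pi$ if $j,j'$ lie in one block. Otherwise it is surjective, because of the factors $H_c^*(B\Gm)$. The differentials in the spectral sequence of the stratification go from $E_\pi$ to terms $E_{\pi'}$ with $\|\pi'\|<\|\pi\|$. Such a $\pi'$ does not refine $\pi$, so some $x_j-x_{j'}$ is surjective on the source and nilpotent on the target. By induction on the page, all differentials vanish.
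\end{proof}

\subsection{Local Constancy}
\begin{lemma}\label{lem:kummer}
If the $\chi_j$ are not all equal, then $H_c^*(\cY^s_J,\cL_\chi)=0$.
\end{lemma}
\begin{proof}
Write $J=J'\sqcup J''$, where $J'$ is a level set of $j\mapsto\chi_j$. Let $P(C)$ be the Poincar\'e series of $H_c^*(\cY_C,\cL_\chi)\langle c(C)\rangle$. By Proposition \ref{prop:HN} and induction on $|J|$, it suffices to prove that $P(J)=P(J')P(J'')$. By \eqref{eq:bc} we may permute the $\chi_j$ by $W$, and so assume that $J'$ is an initial segment of every flag.

Let $\cY^+\subset\cY_J$ be the locus where the $J'$-steps of the flags form a subrepresentation. It is a vector bundle stack over $\cY_{J'}\times\cY_{J''}$ of relative dimension $c(J)-c(J')-c(J'')$. So we must show that $H_c^*(\cY_J\setminus\cY^+,\cL_\chi)=0$.

Transport the flags by the partial products of $\mu$. For a given arrow, equip $V$ and $V'$ with the flags sitting at the sources of $1+ab$ and $1+ba$, and let $V_0,V_0'$ be their $J'$-steps. We impose successively, arrow by arrow, the closed conditions $aV_0'\subseteq V_0$ and $bV_0\subseteq V_0'$. When all of them hold, every factor of $\mu$ preserves the $J'$-steps, and we have reached $\cY^+$. It is enough to show that each discarded locus has no cohomology.

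On the locus where $aV'_0\not\subseteq V_0$, fix all the transported flags and all the maps except $b$. Choose bases $(e_j)$, $(e'_j)$ adapted to the two flags in which $a$ is a partial permutation matrix. Then $ae'_j=e_{j'}$ for some $j\in J'$ and $j'\in J''$. The first substitution \eqref{eq:subst}, with $\epsilon=(z-1)e'_j\otimes e_{j'}^*$, is an action of $z\in\Gm$. It fixes all the transported flags, and multiplies $t_{j'}$ by $z$ and $t_j$ by $z^{-1}$. So $\cL_\chi$ is equivariant against a nontrivial Kummer sheaf, and the fiber has no compactly supported cohomology.

On the locus where $aV_0'\subseteq V_0$ but $bV_0\not\subseteq V'_0$, fix everything except $a$. In suitable adapted bases $be_j=e'_{j'}$ with $j\in J'$ and $j'\in J''$. We use the second substitution with $\epsilon'=(z-1)e_j\otimes e'^*_{j'}$. It does not change $a|_{V'_0}$, so it preserves the locus, and the same argument applies.
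\end{proof}

\begin{prop}\label{prop:T}
\mbox{}
\begin{enumerate}
\item On $\sT_J$ the operators $x_j-x_{j'}$ and $y_j-y_{j'}$ are nilpotent, $\bar x$ is surjective, and $\bar y$ is injective.
\item The spaces $\sH_J$ and $\bigoplus_\pi\bigotimes_{C\in\pi}\sT_C$ have the same finite dimension in each degree and weight.
\item For generic $(q,\theta)$, the sign-isotypic part of $\sT_J$ is
\[
H_c^*\big(\cM^q_\theta(\alpha)\big)\langle d\rangle\otimes H_c^*(B\Gm)\otimes k[\bar y].
\]
\end{enumerate}
\end{prop}
\begin{proof}
Let $\cG$ be the compactly supported direct image to $T^1$ of the constant sheaf on the coarse space of $\cY_J^s$. The Mellin transform of Gabber--Loeser \cite[\S3]{GL} is an exact conservative functor from perverse sheaves on a torus to coherent sheaves on its regular scheme of tame characters. Its derived fibers compute twisted cohomology. By Lemma \ref{lem:kummer}, each simple perverse constituent $\cG'$ of the Verdier dual of $\cG$ has a nonzero transform supported at the trivial character. The top Tor group of this transform is $H^{1-N}(T^1,\cG')$, which is therefore nonzero. Hence $\cG'$ is constant, and $\cG$ is an iterated extension of shifts of the constant sheaf.

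It follows by d\'evissage that the $y_j-y_{j'}$ are nilpotent on $H_c^*(\cY^s_J,\hL)$. It also follows that, for any $t\in T^1$, the Gysin map $\delta_t\langle1-N\rangle\otimes k[\bar y]\to\hL|_{T^1}$ induces an isomorphism
\begin{equation}\label{eq:gysin}
H_c^*(\cY^s_{J,t})\langle1-N\rangle\otimes k[\bar y]\xrightarrow{\ \sim\ }H_c^*(\cY^s_J,\hL).
\end{equation}
So $y_j-y_{j'}$ is injective on $E_\pi$ when $j,j'$ lie in different blocks. Therefore $\sT_J=E_{\{J\}}$, and (1) and (2) follow from Proposition \ref{prop:HN}.

For (3), take $\vartheta$ to be a small perturbation of $\theta$. Then $\cY^s_J$ lies in the open substack $\cY^\theta_J$ where the underlying representation is $\theta$-semistable, and it contains the $\theta$-stable locus. Over $t=q$, a subrepresentation of dimension $\beta$ satisfies $q^\beta=1$, as one sees by taking determinants. By genericity $\cY^s_{J,q}=\cY^\theta_{J,q}$. Since $\theta$-semistability does not involve the flags, the Springer action makes $H_c^*(\cY^\theta_{J,q})\otimes k[\bar y]\to\sH_J$ equivariant. By \eqref{eq:gysin} this map is an isomorphism onto $\sT_J$, after twisting the source by $\langle c(J)+1-N\rangle$. The sign part of $H_c^*(\cY^\theta_{J,q})$ is the cohomology of a $\Gm$-gerbe over $\cM^q_\theta(\alpha)$, twisted by $\langle-\nu\rangle$. Finally, $c(J)+1-N-\nu=d$.
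\end{proof}

\section{Convolution of Character Sheaves}\label{sec:conv}
\subsection{Convolution Ideals}
Let $\cD_G$ be the ind-completion of the category of constructible graded sheaves on $G/G$. Write $*$ for convolution defined by the ordinary direct image along multiplication, and $*_!$ for its compactly supported version. The bifunctor $*$ is associative and commutative up to isomorphism, with unit $\delta=\delta_1$. Let $\cK^\dagger$ be the Verdier dual of a constructible $\cK$, pulled back by inversion. Then $-*_!\cK^\dagger$ is left adjoint to $-*\cK$.

Let $\cC_G\subset\cD_G$ be the localizing subcategory generated by $\Ind k$, and let $\Pi$ be the right adjoint of the inclusion. By the K\"unneth formula $\cC_{G\times H}=\cC_G\otimes\cC_H$, and $\Pi$ commutes with external products. It therefore suffices to prove the results of this section for $G=GL_n$. Write $\Ind k=\bigoplus_\lambda\cA_\lambda\otimes S^\lambda$. Fix a total order $\ge$ on partitions refining dominance, and let $\cC_{\ge\lambda}$ be generated by the $\cA_\kappa$ with $\kappa\ge\lambda$.

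\begin{lemma}\label{lem:ideal}
The category $\cC_{\ge\lambda}$ and its right orthogonal are ideals of $(\cD_G,*)$. In particular $\Pi\cK\cong\cK*\one$, where $\one=\Pi\delta$ is the unit of $\cC_G$.
\end{lemma}
\begin{proof}
Let $P$ be the standard parabolic subgroup of type $\kappa$, and let $\on{Av}_P$ be the direct image along $G/P\to G/G$ (conjugation actions). The sheaf $\on{Av}_P(k_P)$ is the sum of $\cA_\kappa$ and of sheaves indexed by partitions dominating $\kappa$. So these sheaves, for $\kappa\geq\lambda$, generate $\cC_{\ge\lambda}$.

For either convolution we have $\on{Av}_P(k_P)*\cK=\on{Av}_P(k_P*\cK)$, and $k_P*\cK$ is $P\times P$-equivariant. It is thus built from intersection complexes $IC_w$ of Schubert varieties with $w$ maximal in $W_Pw$. Now $\on{Av}_P(IC_w)$ is a summand of $\on{Av}_B(IC_w)$. By Lusztig \cite{Lu} (see also \cite{AN}), the latter is a sum of shifts of the $\cA_\eta$, and the total multiplicity of $\cA_\eta$ is the trace on $S^\eta$ of the Kazhdan--Lusztig element $C'_w\in kW$. The image of $C_w'$ consists of $W_P$-invariants, so the trace vanishes unless $\eta\trianglerighteq\kappa$. Membership in $\cC_{\ge\lambda}$ can be tested after forgetting the grading, since forgetting is conservative and commutes with projection to $\cC_{\ge\lambda}$.

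Hence $\cC_{\ge\lambda}$ is an ideal for $*$ and for $*_!$. By adjunction its right orthogonal is an ideal for $*$.
\end{proof}

\subsection{Localization of Kernels}
Koszul duality in each coordinate shows that $F_T=\varinjlim\Hom(\cL_r,-)$ is a $W$-equivariant equivalence $\cC_T\simeq\sD_y(R)$. On $\cC_T$ it is also the equivariant stalk at $1$. The unit of $\cC_T$ is $\cL_\infty=\varinjlim\cL_r^\vee$, which corresponds to $\Gamma R$ up to shift and twist. Put $\Res=\mathsf p_*\mathsf q^!$ and
\[
F=F_T\circ\Res=\varinjlim\Hom(\Ind\cL_r,-)\colon\ \cD_G\longrightarrow\sD_y(R).
\]
Note that $F\Pi=F$. For $r=1,2$ let $K_r\in\sD_y(R^{\otimes(r+1)})$ be the kernel of the functor
\[
(\cG_1,\dots,\cG_r)\longmapsto F(\Ind\cG_1*\dots*\Ind\cG_r),\qquad\cG_j\in\cC_T.
\]

If $n=1$, both kernels are the diagonal module $\Gamma R_1$, up to shift and twist. This is clear for $K_1$. The kernel $K_2$ is the product of kernels for $B\Gm$ and for $\Gm$. Each has the cohomology of the diagonal of $(\mathbb A^1)^3$, by the unit property. Each is formal, since that diagonal has no $\Ext^{\geq3}$.

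\begin{lemma}\label{lem:loc}
Suppose that $K_r$ is formal in all ranks smaller than $n$, and $e$-formal in rank $n$. Suppose that its cohomology is, up to shift and twist, $\Gamma(M^\circ\boxtimes R_1)$, where $M^\circ$ is a perfect complex over $(R^\circ)^{\otimes(r+1)}$ and $\Gamma M^\circ$ has a single cohomology module. Then $o_e(K_r)$ lies in the K\"unneth summand $\Ext^e(M^\circ,M^\circ)\otimes R_1$, and it is $x$-torsion for the output copy of $R$.
\end{lemma}
\begin{proof}
By base change, the functor is computed by the cohomology of $Y/B^{r+1}$, or equivalently of $Y/T^{r+1}$, where
\[
Y=\Big\{(b_0,\dots,b_r,g_1,\dots,g_r)\in B^{r+1}\times G^r\ \Big|\ b_0=\prod_{j\geq1} g_jb_jg_j^{-1}\Big\}.
\]
Up to shift and twist, the coefficients are the dualizing complex tensored with the pullbacks of $\cL_\infty,\cG_1,\dots,\cG_r$.

The isogeny $G\to PGL_n\times GL_1$ changes this stack by a finite gerbe and a $\mu_n^r$-torsor. The action of $\mu_n^r$ extends to $\Gm^r$, so it is trivial on Borel--Moore homology. By d\'evissage the isogeny induces an isomorphism of kernels. Thus $K_r$ is the external product of a kernel for $PGL_n$ with $\Gamma R_1$. In particular it is restricted from the quotient ring $(R^\circ)^{\otimes(r+1)}\otimes R_1$. The Ext groups over this ring map isomorphically onto the stated summand, which proves the first claim.

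Let $\mathfrak p\subset k[x]^{\otimes(r+1)}$ be a homogeneous prime that does not contain all differences of the output variables. Let $S\subset T^{r+1}$ be the common kernel of the characters whose Chern classes lie in $\mathfrak p$. By the localization theorem, the inclusion $Y^S\subset Y$ induces an isomorphism of kernels after inverting some homogeneous $f\notin\mathfrak p$. The fixed locus is empty unless the $r+1$ projections $S\to T$ are $W$-conjugate. In that case, after permuting variables, it is the variety $Y$ for the centralizer $L$ of the output projection. As $L$ is a proper Levi subgroup, its kernel is a product of formal ones. So $K_r[f^{-1}]$ is formal, and a power of $f$ kills $o_e(K_r)$.
\end{proof}

\subsection{The Equivalence}
An equivalence of the following kind is proved in \cite{Li,HL2}. We give a proof because we need its compatibility with $F$ and $\Ind$.

\begin{prop}\label{prop:equiv}
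The functor $F$ lifts to an equivalence $\cC_G\simeq\sD_y(A)$, under which $\Ind$ becomes $A\otimes_R-$ and $W$ acts on the cohomology of $F$ by the Springer action.
\end{prop}
\begin{proof}
The Bruhat decomposition filters $\Res\circ\Ind$ by the functors $w_*$. There is no $\Ext^1$ between distinct graphs, so the cohomology of $K_1$ is the $R$-bimodule $\Gamma A$. By Lemmas \ref{lem:loc} and \ref{lem:HH} and induction on $n$ and $e$, the kernel $K_1$ is formal. That is, $\Res\circ\Ind\cong\bigoplus_ww_*$ on $\cC_T$.

By adjunction the summands give natural transformations $\Ind\circ w_*\to\Ind$. The maps $\Ind(w_*\cL_\infty)\to\Ind\cL_\infty$ of degree and weight zero that commute with monodromy form a line. So we may rescale each transformation to agree with the Springer isomorphism on $\cL_\infty$. It is then invertible, since $\cL_\infty$ generates $\cC_T$. It also agrees with the Springer isomorphism on $\cL_r$, which embeds in a sum of twists of $\cL_\infty$.

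The pairs $(w,\eta)$, with $\eta\colon\Ind\circ w_*\cong\Ind$ agreeing with the Springer isomorphism on $\cL_\infty$, thus form an $\infty$-group surjecting onto $W$. The higher homotopy groups of its kernel are $k$-vector spaces. The group of components of the kernel is unipotent, because an endomorphism of $K_1$ vanishing on cohomology is nilpotent. A finite group has no higher cohomology with coefficients in $k$-vector spaces, so the surjection splits.

Therefore $\Ind$ descends to the category of $W$-coinvariants of $\cC_T$, which is $\sD_y(A)$. The resulting functor is fully faithful because $\bigoplus w_*\to\Res\circ\Ind$ is an isomorphism. It is essentially surjective by the definition of $\cC_G$.
\end{proof}

The cohomology of $F(\delta)$ is $H_*^G(G/B)\otimes k[y]^*=k[x]\otimes k[y]^*\otimes\sgn$, up to shift and twist. This is the cohomology of $\Gamma R$, which has no higher self-extensions. We define
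\[
\Phi=\cP^\vee\otimes_AF(-)\colon\ \cD_G\longrightarrow\sD_y(X),
\]
shifted and twisted so that $\Phi(\delta)=\Gamma\cO$. It restricts to an equivalence on $\cC_G$. Up to shift and twist, $\Phi(\cA_\lambda)=\cG_\lambda$.

For a standard Levi subgroup $L$ and $\cK\in\cD_L$, parabolic induction gives a map $F(\cK)\to F(\Ind_L^G\cK)$ in $\sD(R)$ that is $W_L$-equivariant on cohomology. Its translates give an isomorphism
\begin{equation}\label{eq:levi}
\textstyle\bigoplus_{w\in W/W_L}w_*F(\cK)\cong F(\Ind_L^G\cK).
\end{equation}
Indeed, this is clear for $\cK=\Ind k$. Both sides vanish on $\cC_L^\perp$, since the left adjoint of $\Ind_L^G$ sends $\cC_G$ to $\cC_L$ by the Bruhat decomposition.

\subsection{Convolution is the Tensor Product}
\begin{thm}\label{thm:conv}
Under $\Phi$, the bifunctor $*$ on $\cC_G$ is isomorphic to the tensor product on $\sD_y(X)$.
\end{thm}
\begin{proof}
We identify the two categories by $\Phi$ and argue by induction on $n$.

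\smallskip\noindent{\em Step 1: $\cC_{\ge\lambda}$ consists of the objects supported on $Z_{\ge\lambda}=\bigcup_{\kappa\ge\lambda}Z_\kappa$.}
One inclusion is Lemma \ref{lem:cells}(2). For the other, let $M$ be supported on $Z_{\ge\lambda}$ and right orthogonal to $\cC_{\ge\lambda}$; we must show $M=0$. By descending induction, $M$ has no local cohomology along $Z_{>\lambda}$. So it is the direct image of an object on the affine set $U_\lambda$ supported on $\overline Z_\lambda$. By the graded Hopkins--Neeman theorem \cite{DS}, a perfect complex on an affine scheme generates all objects supported on its support. As $M$ is orthogonal to $\cG_\lambda$, it vanishes.

\smallskip\noindent{\em Step 2: the cohomology of the kernel.}
Let $\one_\lambda$ be the cone of $\Gamma_{Z_{>\lambda}}\cO\to\Gamma_{Z_{\ge\lambda}}\cO$. By Lemma \ref{lem:ideal} and Step 1, we have $M*\Gamma_{Z_{\ge\lambda}}\cO\cong\Gamma_{Z_{\ge\lambda}}M$, and hence $M*\one_\lambda\cong M\otimes\one_\lambda$. The objects $\one_\lambda$ generate $\sD_y(X)$, since each $Z_\lambda$ lies in an affine open set. Consequently $M*M'$ always lies in the localizing subcategory generated by the objects $M\otimes\one_\lambda$.

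Let $U'\subset X$ be a torus-stable affine open set, and convolve the triangle $\Gamma_{Z\setminus U'}\cO\to\one\to\one\otimes\cO_{U'}$ with $M'$. By what we have just seen, the first term is supported off $U'$ and the third is a direct image from $U'$. So $(\one\otimes\cO_{U'})*M'$ is canonically the localization $M'\otimes\cO_{U'}$.

Therefore the sections of the kernel of $*$ over a product $U_0\times U_1\times U_2$ of such open sets are $R\Gamma_Z(U_0\cap U_1\cap U_2,\cO)$, compatibly with restriction. By the universal property of localization, functions on each $U_j$ act on the cohomology by multiplication. So the cohomology sheaf of the kernel is $\mathcal H^n_Z(\cO)$, placed on the small diagonal $\Delta\subset X^3$. By Lemma \ref{lem:cells}(1), the $A^{\otimes3}$-module $K_2$ has the same cohomology $H^n_Z(X,\cP\otimes\cP^\vee\otimes\cP^\vee)$ as the kernel $\Gamma\cO_\Delta$ of the tensor product, and the latter kernel is formal.

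\smallskip\noindent{\em Step 3: $K_2$ is formal.}
Suppose it is $e$-formal, with $e$ odd, and put
\[
E^r=\Ext^e_{(X^\circ)^{r+1}}(\cO_\Delta,\cO_\Delta)\otimes R_1 .
\]
By Lemma \ref{lem:loc}, $o=o_e(K_2)$ is an $x$-torsion element of $E^2$. Let $d^0,\dots,d^3\colon E^2\to E^3$ be the direct images along the maps sending $(p_0,p_1,p_2)$ to
\[
(p_0,p_0,p_1,p_2),\quad(p_0,p_1,p_1,p_2),\quad(p_0,p_1,p_2,p_2),\quad(p_0,p_1,p_2,p_0).
\]
By \eqref{eq:add} and Lemma \ref{lem:cells}(1), the kernels of the two triple convolutions have obstructions $d^1o+d^3o$ and $d^0o+d^2o$. These kernels are isomorphic. The isomorphism acts on cohomology by an automorphism of $\Gamma\cO_\Delta$ of bidegree zero, that is, by a scalar. Hence $\sum(-1)^jd^jo=0$. In the same way, commutativity shows that $o$ is invariant under the exchange $\sigma$ of $p_1$ and $p_2$.

Let $\cU=\Delta^*\Delta_*\cO$ for the diagonal of $X^\circ\times X^\circ$. By adjunction $E^r=\Ext^e(\cU^{\otimes r},\cO)\otimes R_1$, and the $d^j$ are dual to the face maps of the bar complex of the augmented commutative algebra $\cU$. By the multiplicative Hochschild--Kostant--Rosenberg theorem \cite{TV}, $\cU\cong\on{Sym}(\Omega^1[1])$.

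For a vector space $V$, the group $\on{Tor}_2^{\on{Sym}V}(k,k)=\Lambda^2V$ is spanned by antisymmetric tensors. So, with $S=\on{Sym}V$ and $\partial$ the bar differential, the sequence
\[
S^{\otimes3}\oplus S^{\otimes2}\xrightarrow{(\partial,\ 1-\sigma)}S^{\otimes2}\xrightarrow{\ \partial\ }S
\]
is exact. It is a sequence of Schur functors in characteristic zero, hence split. It therefore stays exact when we substitute $\Omega^1[1]$ for $V$ and apply any additive functor. We apply the functor taking $\cG$ to the $x$-torsion in $\Ext^e(\cG,\cO)\otimes R_1$. This shows that $o$ is the coboundary of an $x$-torsion element of $E^1$. By Lemma \ref{lem:HH}, $o=0$.
\end{proof}

The \emph{fusion} functor $\mathsf m\colon\cD_{G\times G\times H}\to\cD_{G\times H}$ restricts the equivariance to the diagonal copy of $G$ and takes the direct image along multiplication.

\begin{corollary}\label{cor:fusion}
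We have $\Phi(\mathsf m\cK)\cong\Delta^*\Phi(\cK)$, where $\Delta$ is the diagonal in the two fused factors.
\end{corollary}
\begin{proof}
Convolving $\mathsf m\cK$ on the left or right with an object of $\cD_G$ is the same as convolving $\cK$ with it in the first or second factor. Hence $\Pi\mathsf m\cK\cong\one*\mathsf m\cK*\one\cong\mathsf m\Pi\cK$. On $\cC_G\otimes\cC_G\otimes\cC_H$ the functor $\mathsf m$ is convolution of the first two factors, so Theorem \ref{thm:conv} applies.
\end{proof}

\section{The Complex of an Arrow}\label{sec:arrow}
Let $n,m\geq1$. Let $\cB_{n,m}$ be the variety of pairs consisting of an $n\times m$ matrix $a$ and an $m\times n$ matrix $b$ with $1+ab$ invertible. Its moment map is $\mu=(1+ab,(1+ba)^{-1})$. Put $\cK_{n,m}=\mu_*k\langle nm\rangle\in\cD_{GL_n\times GL_m}$. The affine space $\{a=0\}$ gives a Gysin map $\gamma\colon\delta\to\cK_{n,m}$.

\subsection{The Case $m=1$}
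\begin{lemma}\label{lem:m1}
For $m=1$, the map $\Phi(\gamma)$ is isomorphic to the canonical map $\Gamma\cO\to\Gamma\cI_n^\vee$ on $X_n\times\mathbb A^2$.
\end{lemma}
\begin{proof}
Let $G=GL_n\times GL_1$. The cone $\cK'$ of $\gamma$ is the direct image from $\{a\neq0\}$. There $1+ab$ preserves the line $\on{im}a$ and acts trivially on the quotient, and its other entries are arbitrary. So, up to shift and twist, $\cK'=\Ind_L^G(\cK''\boxtimes\delta)$ with $L=\Gm^2\times GL_{n-1}$. Here $\cK''$ is the direct image of $k$ under the map $\Gm/\Gm\to\Gm^2/\Gm^2$ given by $t\mapsto(t,t^{-1})$ and the diagonal homomorphism.

The cohomology of $F(\cK'')$ is that of $\Gamma\cO_\Delta$ on $\mathbb A^2\times\mathbb A^2$, and it is formal because $\cO_\Delta$ has no $\Ext^{\ge3}$. By \eqref{eq:levi}, $F(\cK')$ is formal and is induced from the $R\rtimes\mathfrak S_{n-1}$-module $\Gamma(\cO_\Delta\boxtimes R_{n-1})$. Let $\cZ\subset X_n\times\mathbb A^2$ be the universal subscheme. Since $(\cP_n^\vee)^{\mathfrak S_{n-1}}=\cV^\vee$, we get $\Phi(\cK')\cong\Gamma\cO_\cZ^\vee$ up to shift and twist.

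Now $\Ext^*(\cO_\cZ^\vee,\cO)=H^*(\cO_\cZ)=R_n^{\mathfrak S_{n-1}}$ is a cyclic module over $\on{End}(\one)=R_n^{\mathfrak S_n}\otimes R_1$. So the connecting map $\Phi(\cK')\to\Gamma\cO[1]$ is the canonical map followed by a homogeneous endomorphism $f$ of $\one$. It remains to show that $f$ is a nonzero scalar.

Nonequivariant cohomology $H^*(G,-)$ factors through $\Pi$, since it is obtained from $\Hom(k,-)$ by base change along $H^*(BG)\to k$. If $f$ were not a nonzero scalar, it would act by zero on $H^*(G,\one)=k$. Then $\gamma$ would be injective on cohomology. But the class of $\{a=0\}$ in $H^{2n}(\cB_{n,1})$ is zero, being restricted from $\mathbb A^{2n}$.
\end{proof}

\subsection{The General Case}
Let now $G=GL_m$ and $H=GL_n$. Let $\tau_G\colon\cD_{H\times G}\to\cD_H$ restrict to $H\times\{1\}$ and take $G$-equivariant cohomology. Let $\mathsf Q\colon\cD_{H\times G}\to\cD_{H\times T}$ restrict to the big cell $U_-TU$ and take the direct image to $T$.

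\begin{lemma}\label{lem:contract}
There is an isomorphism $\tau_G(\cK*\Ind\cL)\cong\tau_T(\mathsf Q\cK*\cL)$, natural in $\cK\in\cD_{H\times G}$ and $\cL\in\cC_T$. On $\cC_G$, the functor $\tau_G$ is $R\Gamma(X_m,\Phi(-))$ up to shift and twist.
\end{lemma}
\begin{proof}
Let $\on{pr}\colon G\to G/U$. By proper base change, the left side is the $T$-equivariant stalk at the base point of the complex $\on{pr}_*\cK*\cL$ on $G/U$. This complex is equivariant for conjugation by $T$, and a regular cocharacter contracts the open set $U_-\times T\subset G/U$ onto $T$. By the contraction principle, its restriction to $T$ is its direct image from $U_-\times T$. That direct image is $\mathsf Q\cK*\cL$.

Taking $\cK=\delta$ gives $\tau_G\circ\Ind\cong\tau_T=F_T$. So the kernel of $\tau_G$ is an $A$-module whose restriction to $R$ is $\Gamma R$. Hence $\tau_G$ is either the invariant part or the sign part of $F$. The constant sheaf has $\tau_G(k)=k[x]^W$ and $F(k)=k[x]$, so it is the invariant part. Now use $\cP^W=\cO$.
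\end{proof}

\begin{prop}\label{prop:arrow}
We have $\Phi(\cK_{n,m})\cong\Gamma\cS_{n,m}^\vee$.
\end{prop}
\begin{proof}
Number the coordinates so that $(1+ba)^{-1}$ lies in the big cell exactly when the leading principal minors of $1+ba$ are nonzero. Let $a_j$ be the columns of $a$ and $b_j$ the rows of $b$. Put $g_j=1+\sum_{i\le j}a_ib_i$, so that $\det g_j$ is the $j$th such minor. With $b_j'=b_jg_{j-1}^{-1}$ we have
\[
g_j=(1+a_jb'_j)g_{j-1},\qquad 1+b_j'a_j=\det g_j/\det g_{j-1}.
\]
So $(a,b)\mapsto(a_j,b_j')_j$ identifies the preimage of the big cell with $\cB_{n,1}^m$, equivariantly for $H\times T$ (cf.\ \cite{Bo}). It follows that $\mathsf Q\cK_{n,m}$ is obtained from $\cK_{n,1}^{\boxtimes m}$ by fusing the $m$ copies of $H$, compatibly with the maps $\gamma$.

Apply Lemma \ref{lem:contract} to $\gamma$, after convolving with the unit of $\cC_H$, and regard both sides as functors of $\cL$. By Theorem \ref{thm:conv}, Corollary \ref{cor:fusion} and Lemma \ref{lem:m1}, comparing kernels gives
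\begin{equation}\label{eq:splay}
R\Gamma\big(X_m,\ \cP_m^\vee\otimes\Phi(\cK_{n,m})\big)\cong\Gamma\big((\cI_n^{\otimes m})^\vee\big)\quad\text{on }X_n\times\on{Spec}R_m .
\end{equation}
This is compatible, up to a scalar, with the maps from $\Gamma\cO$ to both sides; the case $\cK=\delta$ shows that no shift or twist intervenes.

It remains to match the $\mathfrak S_m$-actions. The complex $\cI_n^\vee$ is an extension of a twist of $\cV^\vee[-1]$ by $\cO$. So $(\cI_n^{\otimes m})^\vee$ is filtered by twists of $(\cV^\vee)^{\otimes i}\otimes R_{m-i}[-i]$, beginning with $\cO$. By Lemma \ref{lem:cells}(1), the functor $R\Gamma(X_n,\cP_n\otimes\Gamma(-))$ sends each of these terms to a module placed in degree $n+m$. Hence the right side of \eqref{eq:splay} is formal over $A_n\otimes R_m$, and the map to it from $\Gamma\cO$ is injective on cohomology. By Section \ref{sec:obs}, the left side is formal over $A_n\otimes A_m$.

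The two actions of an element of $\mathfrak S_m$ on the cohomology differ by an automorphism of bidegree zero. This is a scalar, because $\cI_n^{\otimes m}$ is torsion-free of rank one on $X_n\times\on{Spec}R_m$. The scalar is $1$, because the map from $\Gamma\cO$ is equivariant for both actions. So \eqref{eq:splay} holds over $A_m$. Finally, \eqref{eq:S} and Grothendieck duality give $R\Gamma(X_m,\cP_m^\vee\otimes\cS_{n,m}^\vee)=(\cI_n^{\otimes m})^\vee$, and $R\Gamma(X_m,\cP_m^\vee\otimes-)$ is an equivalence.
\end{proof}

\section{Cohomology of Multiplicative Quiver Varieties}\label{sec:proofs}
\subsection{Proof of Theorem \ref{main}}
Let $\cK_\alpha=\mu_*k\langle\frac12\dim\Rep(\alpha)\rangle\in\cD_G$. It is obtained by repeated fusion from the external product of the complexes $\cK_{\alpha_{t(h)},\alpha_{s(h)}}$ and one copy of $\delta$ for each vertex. By Corollary \ref{cor:fusion} and Proposition \ref{prop:arrow}, $\Phi(\cK_\alpha)\cong\Gamma\cE_\alpha^\vee$. Put
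\[
\cF_J=R\Gamma(X_\alpha,\ \cP^\vee\otimes\cE_\alpha),
\]
a perfect complex of bigraded $A$-modules. Then $F(\cK_\alpha)\cong\Gamma(\cF_J^\vee)$, up to a shift and twist that do not depend on the arrows.

We now take graded duals. By Verdier duality and \eqref{eq:bc}, the dual of the cohomology of $F(\cK_\alpha)$ is $\sH_J\langle-\dim B\rangle$. Write $H^*_x$ for local cohomology along $x_1=\dots=x_N=0$. The dual of the cohomology of $\Gamma(\cF_J^\vee)$ is $H_x^*(\cF_J)$ up to a fixed shift and twist, as one checks on free modules. We obtain an isomorphism of $A$-modules
\begin{equation}\label{eq:H}
\sH_J\cong\bigoplus_lH^{N+l}_x(\cF_J),
\end{equation}
in which a class of bidegree $(r,s)$ in $H_x^{N+l}$ has degree $2r+l$ and weight $2r-2s$. The normalization is fixed by the quiver without arrows, for which both sides are $H_c^*(BT)\otimes k[y]$.

The sign part of $\cP^\vee$ is $\cO(-1)$, and $\cE_\alpha$ is pulled back from $X^\circ_\alpha$ by translation invariance. So \eqref{eq:H} identifies the sign part of $\sT_J$ with
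\begin{equation}\label{eq:sign}
\textstyle\bigoplus_l\sV^l(\alpha)\otimes H^1_x(R_1).
\end{equation}
Since $H^1_x(R_1)=H_c^*(B\Gm)\otimes k[\bar y]$, Proposition \ref{prop:T}(3) shows that $\bigoplus_l\sV^l(\alpha)$ and $H_c^*(\cM^q_\theta(\alpha))\langle d\rangle$ have the same dimension in each degree and weight.\hfill\qedsymbol

\subsection{Proof of Theorem \ref{formula}}
By \eqref{eq:H}, the modules $\sH_J$ and $\sT_J$ are triply graded. We refine Proposition \ref{prop:T}(2) so as to respect this grading and the action of $W$. Filter $\sH_J$ by the dimension of support in $\on{Spec}k[y]$, and let $\on{gr}\sH_J$ be the associated graded.

Fix a set partition $\pi$. Let $\Delta_x$ and $\Delta_y$ be the products of the $x_j-x_{j'}$ and of the $y_j-y_{j'}$ over pairs in different blocks. Let $U_\pi\subset\on{Spec}R$ be the open set where points in different blocks are distinct. Over $U_\pi$, the Hilbert schemes and Procesi bundles decompose \'etale locally according to the blocks, and by \eqref{eq:S} so do the complexes $\cS_{n,m}$. This gives canonical isomorphisms
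\[
\phi_\pi\colon\ \boxtimes_{C\in\pi}\,\cF_C\big|_{U_\pi}\xrightarrow{\ \sim\ }\cF_J\big|_{U_\pi},
\]
which are permuted by $W$. Since $\Delta_x$ vanishes off $U_\pi$, some multiple $\Delta_x^e\phi_\pi$ extends to a homogeneous morphism $\psi$ on all of $\on{Spec}R$.

Consider $\sT_\pi=\bigotimes_C\sT_C\subseteq H_x^*(\boxtimes_C\cF_C)$. By Proposition \ref{prop:T}(1), $\Delta_x$ is surjective on $\sT_\pi$, and the support in $\on{Spec}k[y]$ of each nonzero element is the partial diagonal of $\pi$. The rule $\Delta_x^em\mapsto\psi(m)$ defines a map $\sT_\pi\to\on{gr}_{|\pi|}\sH_J$. Indeed, after inverting $\Delta_y$ it is the map induced by $\phi_\pi$, so it is well defined, injective and independent of $\psi$. Different $\pi$ have different diagonals. We thus obtain a $W$-equivariant, triply graded injection
\[
\textstyle\bigoplus_\pi\bigotimes_{C\in\pi}\sT_C\longrightarrow\on{gr}\sH_J .
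\]
It is bijective by Proposition \ref{prop:T}(2).

Take sign parts and sum over $\alpha$. Under permutations of blocks, the sign character cancels the Koszul signs due to the shift by $N$ in \eqref{eq:H}. The left side therefore becomes the symmetric algebra, with parity given by $l$, on the sum of the spaces \eqref{eq:sign}. The character of $H^1_x(R_1)$ is $1/((u-1)(1-v))$, expanded in $u^{-1}$ and $v$. So the Euler characteristic of this symmetric algebra is the plethystic exponential in the theorem.

On the right side we obtain the same expansion of $\sum_\alpha(-1)^{N}\chi(X_\alpha,\cE_\alpha(-1))z^\alpha$, which we compute by torus localization. At $I_\lambda\in X_n$, the cotangent weights are $u^{\on{arm}+1}v^{-\on{leg}}$ and $u^{-\on{arm}}v^{\on{leg}+1}$, and $\cO(1)$ has weight $\prod u^{\on{arm}}v^{\on{leg}}$ \cite{H2}. Together with the sign $(-1)^n$, each vertex thus contributes $1/\mathsf w_\lambda$. The ideal $I_\lambda$ has a free resolution whose generators have virtual character $1-(1-u)(1-v)B_\lambda$. By \eqref{eq:S} and (P1), the derived fiber of $\cS_{n,m}$ at $(I_\lambda,I_\kappa)$ therefore has character $\mathsf S_{\lambda\kappa}$. This gives the sum in the theorem.\hfill\qedsymbol

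\end{document}
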